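\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{Thm}{Theorem}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}[prop]{Lemma}
\theoremstyle{remark}
\newtheorem{rmk}[prop]{Remark}
\numberwithin{equation}{section}

\newcommand{\on}{\operatorname}
\newcommand{\bbA}{\mathbb A}\newcommand{\bbF}{\mathbb F}
\newcommand{\bbP}{\mathbb P}\newcommand{\bbQ}{\mathbb Q}
\newcommand{\bbR}{\mathbb R}\newcommand{\bbV}{\mathbb V}
\newcommand{\bbZ}{\mathbb Z}
\newcommand{\calA}{\mathcal A}\newcommand{\calC}{\mathcal C}
\newcommand{\calD}{\mathcal D}\newcommand{\calF}{\mathcal F}
\newcommand{\calG}{\mathcal G}\newcommand{\calH}{\mathcal H}
\newcommand{\calL}{\mathcal L}\newcommand{\calN}{\mathcal N}
\newcommand{\calO}{\mathcal O}\newcommand{\calQ}{\mathcal Q}
\newcommand{\calS}{\mathcal S}
\newcommand{\Fl}{{\mathcal F\ell}}
\newcommand{\GL}{\on{GL}}\newcommand{\Lie}{\on{Lie}}
\newcommand{\Ad}{\on{Ad}}\newcommand{\End}{\on{End}}
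\newcommand{\Spec}{\on{Spec}}\newcommand{\Fil}{\on{Fil}}

\title{On affine Schubert varieties as local models for families of abelian varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We prove that every Schubert variety in the affine flag variety of a split, simply-connected, almost simple group in characteristic $p$ is the local model of a Hecke tower of projective varieties, finite over a Siegel moduli space. The towers are attached to definite groups over $\bbQ$ and need no Shimura datum. In particular, the admissible locus of any coweight, minuscule or not, is such a local model. For $F_4,E_6,E_7,E_8$ over $\bbQ$ we obtain smooth projective towers in every characteristic.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

In this paper we construct varieties in characteristic $p$ which behave like special fibers of Shimura varieties with Iwahori level, and whose local model is a prescribed affine Schubert variety. The exact statements need some notation and are postponed to \S\ref{main}. Here we explain the problem and the plan of the proof.

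Local models describe the \'etale local structure of moduli spaces of abelian varieties with parahoric level \cite{RZ}. The coherence conjecture of Pappas and Rapoport \cite{PR}, proved by Zhu \cite{Zh}, identifies their special fibers with the admissible loci $\calA(\mu)$, which are unions of Schubert varieties in an affine flag variety. This led to a group theoretical theory of local models \cite{PZ,AGLR}, to local model diagrams for Shimura varieties of abelian type \cite{KP}, and to the Cohen--Macaulay property \cite{HR,HSY}.

Zhu's theorem holds for every type and every coweight. Only a small part of this range has been related to abelian varieties, because a Shimura datum of abelian type requires a classical group and a minuscule coweight \cite{De}. For $G_2,F_4,E_8$ there is no Shimura datum at all. Over function fields, shtukas exist for every group and every bound. The work of Xiao and Zhu \cite{XZ}, which relates the special fibers attached to different coweights, suggests that over $\bbQ$ there should also be more objects in characteristic $p$ than in characteristic zero. Roughly, we prove the following.

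\medskip
\noindent\emph{Let $\Fl_w$ be a Schubert variety of a split group $H$, where $w$ involves all simple reflections. For suitable definite groups $G$ over $\bbQ$ of the type of $H$, there is a tower of projective varieties $X_K$, $K\subset G(\bbA_f^p)$, with a Hecke action, an abelian scheme with monodromy $K$, and a local model diagram
\[X_K\longleftarrow X_K^\sharp\longrightarrow\Fl_w .\]
The minimal Kottwitz--Rapoport stratum of $X_K$ is the Shimura set of $G$.}
\medskip

These are schemes of finite type. The Schubert variety is the one in equal characteristic, and the comparison is not merely up to perfection.

Why does the minuscule condition disappear? The Frobenius $\Phi$ of a Dieudonn\'e module must be integral, and so must $p\Phi^{-1}$. Take $\Phi=b\sqrt p\,\sigma$, where $\sqrt p\,\sigma$ is the Frobenius of a supersingular elliptic curve and $b$ lies in the loop group of $G$. The requirement is then that $b$ and $b^{-1}$ have denominators at most $\sqrt p$. This is an inequality, which $w$ satisfies if it moves some point of the alcove by a small amount. Such $w$ exist in $E_8$ over $\bbQ_p$, and every $w$ becomes small over a sufficiently ramified field.

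No complex variety is available to be reduced modulo $p$, so we build $X_K$ from the inside, in three steps.
\begin{enumerate}
\item We study $p$-divisible groups with $G$-structure bounded by $w$. Their deformation spaces are completions of $\Fl_w$. The chambers and panels of the building of $G(\bbQ_p)$ give a connected configuration of supersingular lines in the Siegel moduli space, and we thicken it by these deformation spaces.
\item We show that the Zariski closure of the thickening has dimension $\ell(w)$, and that its monodromy is that of $G$. Both facts follow from one estimate for the number of sections of line bundles, proved with Hasse invariants.
\item Knowing the monodromy, we extend the crystalline $G$-structure over the normalized closure. The normality of $\Fl_w$ then identifies all the complete local rings.
\end{enumerate}

The closest earlier work is that of B\"ultel \cite{Bu1,Bu2}. Starting from basic points, he used Serre--Tate theory to produce abelian varieties in characteristic $p$ whose $l$-adic monodromy covers a given semisimple group. The idea of deforming along a subgroup which does not come from a Shimura subdatum is his. What is new here is the Hecke tower and the determination of its singularities. Our displays are modeled on those of \cite{BP,KP,Pa}, where they are attached to a minuscule coweight. Proving algebraicity by counting sections is the method of \cite{Ha,Bo}, and the Hasse invariants are constructed as in \cite{GK}. Step (3) follows the pattern of \cite{Ki,KP}, with the monodromy computation replacing Hodge cycles.

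We make no claim about lifting $X_K$ to characteristic zero, and we do not compute its cohomology. For a fixed group $G$ and prime $p$, the method reaches only finitely many $w$.

The paper is organized as follows. In \S\ref{local} we fix the data and state the theorems. Step (1) is carried out in \S\ref{disp}. The Hasse invariants are constructed in \S\ref{lines}. Steps (2) and (3) occupy \S\ref{PfI} and \S\ref{PfII}. The appendix verifies the two numerical hypotheses of the main theorem in the cases announced.

\medskip
\noindent{\bf Notations.} The prime $p$ is arbitrary, $k=\overline{\bbF}_p$ and $W=W(k)$. The Frobenius and Verschiebung of Witt vectors are $\sigma$ and $\mathsf V$. A variety is integral. We write $\bbA_f^p$ for the finite ad\`eles away from $p$.

\section{The local picture, formulation of the theorems}\label{local}

\subsection{Group theoretical data}\label{data}
Let $H$ be a simply-connected, almost simple Chevalley group with maximal torus $T$. Let $\mathbf a\subset X_*(T)_\bbR$ be the open fundamental alcove. Let $a_j$ $(j\in\mathbf S)$ be the simple affine roots, $\alpha_j$ their vector parts, and $s_j$ the simple reflections. Let $\calH$ be the Iwahori group scheme over $\bbZ[t]$ attached to $\mathbf a$, and let $u_j(y)\in H(\bbZ[y][t^{\pm1}])$ parametrize the root group of $-a_j$. Let $\Fl$ be the affine flag variety over $k$. Its Schubert varieties $\Fl_v$ are normal and Cohen--Macaulay \cite{Fa,PR}.

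Let $F$ be a totally real field with a single prime $\mathfrak p$ above $p$. Let $O\subset F_{\mathfrak p}$ be the ring of integers, $\varpi$ a uniformizer, $e$ the ramification index, and $q=p^f$ the order of the residue field. Let $H'$ be an $F$-form of $H$, compact at all real places, with an isomorphism $H'_{F_{\mathfrak p}}\cong H_{F_{\mathfrak p}}$. Put
\[G=\on{Res}_{F/\bbQ}H',\qquad \calG=\on{Res}_{O/\bbZ_p}(\calH\otimes_{\bbZ[t],\,t\mapsto\varpi}O).\]
Let $V$ be a faithful representation of $H'$ over $F$. Write $V\otimes_FF_{\mathfrak p}=V_\bbZ\otimes F_{\mathfrak p}$, where $V_\bbZ$ is a representation of $H$ over $\bbZ$, with weight spaces $V_\chi$.

Fix an element $w$ of the affine Weyl group which involves every $s_j$, and let $d=\ell(w)$. We impose two conditions.
\begin{enumerate}
\item[(S)] There are $x\in\mathbf a$ and $c<e/2$ such that $|\chi(vx-x)|\le c$ for all $v\le w$ and all weights $\chi$ of $V$.
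\item[(P)] There is a rational point $\xi_0\in\mathbf a$ with the following property. For $v\le w$, define $\xi_v$ by $q(v\xi_v-\xi_0)=\xi_v-\xi_0$. Then $\beta(\xi_v)<0$ for every positive affine root $\beta$ with $\ell(vs_\beta)=\ell(v)-1$.
\end{enumerate}

\subsection{Lattices and Hodge filtrations}\label{lattices}
For $r\in\bbR$ let $V_r=\bigoplus_\chi t^{\lceil r-\chi(x)\rceil}V_\chi[t]$. Choose a finite set $J\subset\bbR$ such that every $V_r$ is a power of $t$ times some $V_{r'}$, $r'\in J$. With a symbol $\Pi$, put
\[M^\flat=\bigoplus_{r\in J}(V_r\oplus\Pi V_{r-e/2}),\qquad M_1^\flat=\bigoplus_{r\in J}(V_{r+e/2}\oplus\Pi V_r).\]
Let $M=M^\flat\otimes_{\bbZ[t]}O$, regarded as a $\bbZ_p$-module, and let $N=M[1/p]$. Setting $\Pi^2=p$ makes $\Pi$ an endomorphism of $M$ which commutes with $\calG$. We have $\Pi M=M_1^\flat\otimes_{\bbZ[t]}O$.

\begin{lem}\label{closed}
Over $O$ and over $k[[t]]$, the homomorphism $\calH\to\prod_{r\in J}\GL(V_r)$ is a closed immersion. In particular so is $\calG\to\GL(M)$.
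\end{lem}
\begin{proof}
The torus embeds, since the weights generate $X^*(T)$. Let $a$ be a negative affine root with vector part $\alpha$, and suppose that its root vector $E_a$ preserves all $V_r$. As $E_{-a}$ strictly raises the filtration, so does $[E_a,E_{-a}]$. Hence $p\mid\chi(\alpha^\vee)$ for all weights $\chi$. This is impossible, because $\alpha^\vee$ is primitive in $X_*(T)$.

So the generator of the Lie algebra of each root subgroup of $\calH$ acts nontrivially modulo the uniformizer, and these subgroups embed. By \cite[\S2.2]{BT} the closure of the image of $\calH$ is smooth, with the same big cell. Its points over the strict henselization form a group which contains the Iwahori subgroup. It contains no $\dot s_j$, because $s_jx\neq x$. Therefore the closure is $\calH$.
\end{proof}

Fix a reduced word $w=s_{j_1}\cdots s_{j_d}$. The Bott--Samelson resolution of $\Fl_w$ is covered by charts $\Spec k[y_1,\dots,y_d]$, on which the map to $\Fl$ is given by
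\begin{equation}\label{gamma}
\gamma=\gamma_1(y_1)\cdots\gamma_d(y_d)\in H(\bbZ[y][t^{\pm1}]),\qquad\gamma_i=u_{j_i}\text{ or }\dot s_{j_i}u_{j_i}.
\end{equation}
Condition (S) gives $\gamma^{\pm1}V_r\subset V_{r-c}$ over any field, and hence over $\bbZ[y]$. Thus
\begin{equation}\label{sandwich}
t^eM^\flat\subset\gamma M_1^\flat\subset M^\flat .
\end{equation}
For a $k$-algebra $R$, the ring $O\otimes_{\bbZ_p}W(R)$ is a product of $f$ factors permuted cyclically by $\sigma$. We single out one of them and call it the $0$-th. Likewise $M\otimes R$ is a sum of $f$ copies of $(M^\flat/t^e)\otimes R$. For $y\in\Fl_w(R)$ let $\Fil_y\subset M\otimes R$ be $yM_1^\flat/t^eM^\flat$ in the $0$-th factor, and $M_1^\flat/t^eM^\flat$ in the others. By Lemma \ref{closed}, $y\mapsto\Fil_y$ is a proper monomorphism. So $\Fl_w$ is a closed subvariety of a Grassmannian of $M\otimes k$. It is stable under $\calG_k$, and the orbits are the Schubert cells.

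\subsection{The main theorems}\label{main}

\begin{Thm}\label{MainI}
Assume {\rm(S)} and {\rm(P)}. There is an integral $k$-scheme $X$ with a continuous action of $G(\bbA_f^p)$, with the following properties for every sufficiently small compact open subgroup $K$.
\begin{enumerate}
\item $X_K=X/K$ is a projective variety of dimension $\ell(w)$, and $X\to X_K$ is a pro-\'etale $K$-torsor.
\item There is a polarized abelian scheme $A$ over $X_K$ whose classifying morphism is finite. It is Hecke equivariant up to prime-to-$p$ isogeny. For $l\ne p$, its rational Tate module is the local system attached to $X\to X_K$ and the representation $V^{\oplus2|J|}\otimes_\bbQ\bbQ_l$.
\item There are a $\calG_k$-torsor $X_K^\sharp\to X_K$ of trivializations of the de Rham homology of $A$, and a smooth equivariant surjection $X_K^\sharp\to\Fl_w$ of relative dimension $\dim\calG_k$, given by the Hodge filtration. Every complete local ring of $X_K$ is isomorphic to the corresponding one of $\Fl_w$.
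\item The strata of $X_K$ defined by the Schubert cells are affine. The minimal stratum is the finite set $G(\bbQ)\backslash G(\bbA_f)/\calG(\bbZ_p)K$.
\end{enumerate}
\end{Thm}

In particular $X_K$ is normal and Cohen--Macaulay. Since $X$ is connected, the monodromy group of $A$ is $K$. For a union of Schubert varieties $\Sigma\subset\Fl_w$, part (3) defines Hecke stable closed subschemes $X_{K,\Sigma}\subset X_K$ with local model $\Sigma$.

\begin{Thm}\label{MainII}
Let $p$ be any prime.
\begin{enumerate}
\item For every $H$ and every $w$ as in \S\ref{data}, one can choose $F$, $H'$ and $V$ so that {\rm(S)} and {\rm(P)} hold. Hence every finite union $\Sigma$ of Schubert varieties in $\Fl$ is the local model of a tower $X_{K,\Sigma}$.
\item Let $H$ be of type $F_4,E_6,E_7$ or $E_8$, and let $w$ be a Coxeter element. Then {\rm(S)} and {\rm(P)} hold for $F=\bbQ$, any definite form $G$ split at $p$, and a suitable $V$. The varieties $X_K$ are smooth, of dimension $5,7,8,9$ respectively.
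\end{enumerate}
\end{Thm}

Part (1) applies to the admissible locus $\calA(\mu)^\circ\subset\Fl$ of \cite[\S2.2]{Zh}, for every coweight $\mu$ of the adjoint group.

\section{Displays bounded by $w$}\label{disp}

\subsection{The stack $\calD$}
We use covariant Dieudonn\'e theory. Formal $p$-divisible groups over a $k$-algebra $R$ are equivalent to nilpotent displays. The module $P$ of the display is the value of the Dieudonn\'e crystal on $W(R)\to R$ \cite{Zi1,La}.

We write a display as $(P,Q,\Psi)$, as in \cite[\S3.1]{KP}. Here $Q\subset P$ is the preimage of the Hodge filtration. Given a normal decomposition $P=P_1\oplus P_0$, $Q=P_1\oplus\mathsf VW(R)P_0$, put $\widetilde Q=\sigma^*P_1\oplus\sigma^*P_0$. Then $\Psi:\widetilde Q\to P$ is an isomorphism. An automorphism of $(P,Q)$ acts on $\widetilde Q$ by the rule
\begin{equation}\label{tilde}
\begin{pmatrix}A&B\\C&D\end{pmatrix}\longmapsto\begin{pmatrix}\sigma A&p\,\sigma B\\ \mathsf V^{-1}C&\sigma D\end{pmatrix}.
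\end{equation}
If $R$ is reduced, then $W(R)$ has no $p$-torsion, and $\widetilde Q$ is the image of $\sigma^*Q$ in $\sigma^*P$.

Let $P=M\otimes_{\bbZ_p}W(R)$ with $R$ reduced, and let $Q_y$ correspond to $\Fil_y$. Suppose that $y$ is given by $\gamma$ as in \eqref{gamma}. Substitute $\varpi$ for $t$, and Witt vectors lifting the $y_i$ for the $y_i$. Placing the result in the $0$-th factor, and $1$ in the others, we obtain $\tilde\gamma\in G(W(R)[1/p])$. By \eqref{sandwich} we have $pP\subset\tilde\gamma\Pi P\subset P$ and $Q_y=\tilde\gamma\Pi P+\mathsf VW(R)P$. Therefore
\begin{equation}\label{Qtilde}
\widetilde Q_y=\sigma(\tilde\gamma)\Pi P .
\end{equation}

The quotient $\GL(M)/\calG$ is quasi-affine with affine generic fiber \cite[\S11]{PZ}. So there are a finite free representation $\bbV$ of $\GL(M)$ and a vector $s\in\bbV$ whose orbit map is an immersion $\GL(M)/\calG\to\bbV$, closed on the generic fiber. For a projective module $P'$ of the same rank as $M$, let $\bbV(P')$ be the associated module.

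\begin{lem}\label{good}
Let $R$ be a finitely generated $k$-domain, $P'$ a projective $W(R)$-module of the same rank as $M$, and $s'\in\bbV(P')$. Call a point of $\Spec R$ good if $(P',s')\cong(M,s)$ over $W(\kappa)$, where $\kappa$ is an algebraic closure of its residue field. Assume that the generic point is good. Then the good points form an open set. If all closed points are good, then $\on{Isom}((P',s'),(M,s))$ is a $\calG$-torsor over $W(R)$.
\end{lem}
\begin{proof}
We may assume that $P'$ is free, so that $s'$ is a $W(R)$-point of $\bbV$. For the generic point, $W(R)\to W(\kappa)$ is injective. Hence $s'$ factors through the schematic closure of the orbit of $s$. The orbit is open in its closure, and a point is good exactly when it maps to the orbit. Finally, all closed points of $\Spec W(R)$ lie in $\Spec R$.
\end{proof}

Let $L^+\calG$ be the group scheme $R\mapsto\calG(W(R))$ over $k$.

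\begin{prop}
There is an $L^+\calG$-torsor $\calQ\to\Fl_w$ whose points in a reduced ring $R$ are the pairs
\[(y,b)\in\Fl_w(R)\times G(W(R)[1/p])\quad\text{with}\quad b\,\widetilde Q_y=\Pi P .\]
\end{prop}
\begin{proof}
Let $\Spec R\subset\Fl_w$ be open, and put $P'=\Pi^{-1}\widetilde Q_y\subset P[1/p]$. By \eqref{Qtilde}, the vector $s\in\bbV(P')[1/p]$ is integral on each Bott--Samelson chart. Since $\Fl_w$ is normal, $R$ is the ring of functions on the preimage of $\Spec R$ in the resolution. The same then holds for Witt vectors, so $s\in\bbV(P')$. All points are good, again by \eqref{Qtilde}. We define $\calQ$ by the torsor of Lemma \ref{good}.
\end{proof}

To $(y,b)$ we attach the display $(P,Q_y,\Psi=b\Pi^{-1})$. Its Frobenius is $\Phi=b\Pi\sigma$. In this way $\calQ$ is a reduced closed subscheme of the scheme $\calQ_{\GL}$ of all displays on the module $M$. It is stable under change of basis by $L^+\calG$, that is, under
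\[h\cdot(y,b)=(hy,\ hb\,\sigma(h)^{-1}).\]
Let $\calD=[\calQ/L^+\calG]$ be the quotient by this action. It maps to $[\Fl_w/\calG_k]$.

At a geometric point, $\Phi$ and $p\Phi^{-1}$ raise the filtration defined by $x$ by at least $e/2-c>0$. So every object of $\calD$ gives a formal $p$-divisible group, of which $\Pi$ is an endomorphism.

\subsection{Deformations}

\begin{prop}\label{deform}
Let $z=(y,b)\in\calQ(k)$, and let $Z$ be the completion of $\Fl_w$ at $y$. There is a section $\mathfrak s:Z\to\calQ$ through $z$ such that $Z\to\calD$ is a universal deformation of $z$.
\end{prop}
\begin{proof}
We must choose $\mathfrak s$ so that $(h,y')\mapsto h\cdot\mathfrak s(h^{-1}y')$ identifies the completion of $L^+\calG\times Z$ at $(1,y)$ with that of $\calQ$ at $z$. This is a map between formally smooth objects over $Z$. By induction over small extensions of Artinian rings, it suffices to make it bijective on vertical tangent spaces.

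Both of these spaces are $\mathfrak l=\Lie\calG\otimes_{\bbZ_p}W(k\epsilon)$, where $\epsilon^2=0$. The ideal $W(k\epsilon)=[k\epsilon]\oplus\mathsf VW(k\epsilon)$ is killed by $\sigma$ and by $p$. Define $U:\mathfrak l\to\mathfrak l$ by
\[U(\zeta\otimes[a\epsilon])=0,\qquad U(\zeta\otimes\mathsf V\eta)=p\Ad(b)(\zeta)\cdot\eta .\]
The operator $p\Ad(b)$ raises the filtration by at least $e-2c>0$. So $U$ is well defined and nilpotent.

Let $\mathfrak l_0\subset\mathfrak l$ be the stabilizer of $y$. By \eqref{tilde}, an element $1+\xi$ with $\xi\in\mathfrak l_0$ acts on $\widetilde Q$ by $1+\mathsf V^{-1}C$, where $C$ is the lower left block of $\xi$. It therefore changes $\Psi$ to
\[(1+\xi-\Psi(\mathsf V^{-1}C)\Psi^{-1})\Psi=(1+\xi-U\xi)\Psi .\]
Thus, for any $\mathfrak s$, the differential $\xi\mapsto\xi\cdot z-d\mathfrak s(\xi\cdot y)$ equals $1-U$ on $\mathfrak l_0$. We can change $d\mathfrak s$ by an arbitrary linear map $T_yZ\to\mathfrak l$, and $\mathfrak l/\mathfrak l_0$ injects into $T_yZ$. So we can make the differential equal to $1-U$ on all of $\mathfrak l$. This map is invertible.
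\end{proof}

For $z\in\calD(k)$ we write $Z_z$ for the spectrum of the universal deformation ring. It is normal of dimension $d$.

\subsection{Supersingular lines}\label{ss}
For $j\in\mathbf S$, place $u_j([a])$ in the $0$-th factor of $G(W(k[a])[1/p])$, and put
\[h_j(a)=\prod_{i=0}^{f-1}\sigma^i\big(u_j([a])\big).\]
Then $\sigma(h_j)^{-1}h_j=u_j([a]-[a^q])$. By \eqref{Qtilde},
\begin{equation}\label{line}
y=u_j(a-a^q),\qquad b=\sigma(h_j)^{-1}\sigma^2(h_j)
\end{equation}
is a point of $\calQ(k[a])$. For $g\in G(\bbQ_p)$, the element $\rho=g\,\sigma(h_j)$ carries $b\Pi\sigma$ to $\Pi\sigma$. It is thus a quasi-isogeny to the constant $p$-divisible group with isocrystal $(N\otimes W,\Pi\sigma)$. We call this family over $\bbA^1$ the \emph{chart} $(g,j)$.

Let $\calC\subset G(W[1/p])/\calG(W)$ be the set of all cosets $\rho(a)\calG(W)$, for all charts and all $a\in k$. Each $z=\rho\,\calG(W)\in\calC$ defines an object of $\calD(k)$, with $b=\rho^{-1}\sigma(\rho)$. The elements of $G(\bbQ_p)/\calG(\bbZ_p)$ are called \emph{nodes}. In a chart they are the points $a\in\bbF_q$, and there $y$ is the base point of $\Fl$.

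The usual identity in $\on{SL}_2$ shows that the charts $(g,j)$ and $(g\dot s_j,j)$ glue to a morphism $\bbP^1\to\calD$. We call it a \emph{line of type $j$}. Nodes and lines correspond to chambers and panels of the building of $G(\bbQ_p)$. So any two nodes are joined by a chain of lines.

We now thicken each chart. Take an affine open subset of $\Fl_w$ containing $u_j(\bbA^1)$ as a closed subscheme, for instance the intersection with the opposite big cell. Complete it along this curve, and lift the finite \'etale cover $a\mapsto a-a^q$ to the completion. We obtain a complete ring $R_j$ with quotient $k[a]$, and a regular morphism $\Spec R_j\to\Fl_w$. If $s_j\le v\le w$, the preimage of $\Fl_v$ is normal and connected, hence integral. By formal smoothness we can extend \eqref{line} to a lifting $\Spec R_j\to\calQ$, and we fix one. For each point $z$ of the chart, Proposition \ref{deform} gives a morphism
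\[\theta_z:\Spec\widehat R_{j,z}\to Z_z .\]

\begin{lem}\label{theta}
The morphism $\theta_z$ is finite. For every $v\le w$, it induces a surjection between the preimages of $\Fl_v$.
\end{lem}
\begin{proof}
It respects the stratifications by Schubert cells. So its closed fiber is supported at the closed point if $z$ is a node, and in the germ of the line otherwise. If $\theta_z$ contracted this germ, then $\rho(a)M$ would be constant, by rigidity of quasi-isogenies. This contradicts Lemma \ref{closed}. Hence $\theta_z$ is finite. The two preimages of $\Fl_v$ are both empty, or both integral of dimension $\ell(v)$.
\end{proof}

\section{Line bundles on $\Fl_w$ and $\calD$}\label{lines}

Equivariant sheaves on $\Fl_w$ will always mean $\calG_k$-equivariant ones. They pull back to $\calD$. One example is the Hodge bundle $\omega=\det((M\otimes\calO)/\Fil)^{-1}$.

Let $\mathbf T=T_k^f$ be the reductive quotient of $L^+\calG$. We also view it as a subgroup, by Teichm\"uller lifting. The endomorphism $\sigma^*$ of $X^*(\mathbf T)$ is $p$ times a cyclic shift. Both $X^*(T)$ and the affine Weyl group are placed in the $0$-th factor.

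For $\nu\in X^*(\mathbf T)$ let $\calN_\nu$ be the line bundle on $\Fl_w$ associated with the torsor $\calQ$. It is $L^+\calG$-equivariant, and its tautological trivialization over $\calQ$ is invariant. So \emph{$\calN_\nu$ is trivial on $\calD$}. The kernel of $L^+\calG\to\calG_k$ is pro-unipotent and fixes $\Fl_w$, so it acts trivially on $\calN_\nu$.

Over the fixed point $v$ we may take $b=\sigma(\dot v)^{-1}$. An element $\tau\in\mathbf T$ sends it to $\tau\,\sigma(\dot v^{-1}\tau\dot v)^{-1}b$. With a suitable sign in the definition of $\calN_\nu$, the character of $\mathbf T$ on its fiber at $v$ is therefore
\begin{equation}\label{char}
v\sigma^*\nu-\nu .
\end{equation}
For $\lambda\in X^*(T)$ and $\nu=\sum_{i=0}^{f-1}(\sigma^*)^i\lambda$, this is $qv\lambda-\lambda$. We then write $\calN(\lambda)$ for $\calN_\nu$.

A line bundle on a Schubert cell has a nowhere vanishing section, unique up to a scalar. If the bundle is equivariant and has trivial character at the fixed point, this section is invariant. Since $v\sigma^*-1$ is invertible over $\bbQ$, we get the following.

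\begin{lem}\label{torsion}
Every equivariant line bundle is torsion on the preimage in $\calD$ of a Schubert cell.\qed
\end{lem}

\begin{prop}\label{Hasse}
There is an equivariant line bundle $L$ on $\Fl_w$ with the following property. For every $v\le w$ there are $n>0$, $\lambda\in X^*(T)$, and an invariant section $\on{Ha}_v$ of $L^n\otimes\calN(\lambda)$ over $\Fl_v$, whose zero set is the complement of the open cell.
\end{prop}
\begin{proof}
We work with rational multiples of line bundles and clear denominators at the end. Identify the apartment with the space of affine weights of central charge one. A rational point $\xi$ then gives an equivariant line bundle $\calL(\xi)$, with character $-u\xi$ at the fixed point $u$. By the Chevalley formula, a generator of $\calL(\xi)$ on the open cell of $\Fl_v$ vanishes along the divisor $\Fl_{vs_\beta}$ to an order which is a positive multiple of $\beta(\xi)$. A line bundle on $\Fl_w$ is determined by its degrees on the curves $\Fl_{s_j}$, and hence by its characters. For these facts see \cite{Ma} and \cite[\S10]{PR}.

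Let $L$ be $\calL(\xi_0)^{-1}$, twisted so that its character at $u$ is $u\xi_0-\xi_0$. Put $\lambda=(\xi_v-\xi_0)/q$. Then $L\otimes\calN(\lambda)$ has character $u\xi_v-v\xi_v$ at $u$. So its underlying line bundle is $\calL(\xi_v)^{-1}$, and its generator on the open cell of $\Fl_v$ is invariant. By (P), this generator vanishes to positive order along each boundary divisor. It extends to $\Fl_v$ by normality.
\end{proof}

\section{Proofs I: algebraization}\label{PfI}

\subsection{Counting sections}
Let $\Gamma$ be the intersection of $G(\bbQ)$ with a compact open subgroup of $G(\bbA_f^p)$. It has a finite number $\nu(\Gamma)$ of orbits on the nodes.

For an equivariant coherent sheaf $\calF$ on $\Fl_w$, let $H_\Gamma(\calF)$ be the space of $\Gamma$-invariant families
\[\varphi_z\in H^0(Z_z,\calF),\qquad z\in\calC,\]
such that on each chart the elements $\theta_z^*\varphi_z$ are the germs of one section of $\calF$ over $R_j$. Since $Z_z$ and $R_j$ are flat over $\Fl_w$, the functor $H_\Gamma$ is left exact. Also $H_\Gamma(\calF\otimes\calN(\lambda))=H_\Gamma(\calF)$.

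Suppose that $\calF$ is a torsion-free sheaf on $\Fl_v$. Then \emph{a family is determined by its members at the nodes}. Indeed, if $s_j\le v$, the preimage of $\Fl_v$ in $\Spec R_j$ is integral. So a section over $R_j$ is determined by one germ, and it determines the $\varphi_z$ on the chart by Lemma \ref{theta}. If $s_j\not\le v$, then $\calF$ is zero at the points of the chart other than the nodes.

\begin{prop}\label{growth}
Let $1\neq v\le w$, and let $\calF$ be a torsion-free equivariant coherent sheaf on $\Fl_v$. There is a constant $C$, independent of $\Gamma$, such that for all $m,i\ge0$
\[\dim H_\Gamma(\calF\otimes\omega^m\otimes L^{-i})\le C\,\nu(\Gamma)\,(m+1)^{\ell(v)},\]
and such that this space is zero for $i>C(m+1)$.
\end{prop}
\begin{proof}
Let $v=s_j$. A family gives a section of a vector bundle on each line of type $j$, and is determined by these sections. The bundle is the same on all the lines, and they form at most $\nu(\Gamma)$ orbits. The degree of $L$ on a line is positive, because $\on{Ha}_{s_j}$ vanishes exactly at the nodes. Both claims follow.

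Let $\ell(v)\ge2$. We may replace $\calF$ by its reflexive hull. Consider the exact sequence
\[0\to\calF\otimes L^{-n}\otimes\calN(-\lambda)\xrightarrow{\on{Ha}_v}\calF\to\calF'\to0 .\]
Since $\Fl_v$ is normal, $\calF'$ has no embedded points. So it has a finite equivariant filtration whose graded pieces are torsion-free sheaves on Schubert divisors of $\Fl_v$. By induction, both claims hold for $\calF'$, with exponent $\ell(v)-1$.

A family which is divisible by all powers of $\on{Ha}_v$ vanishes at the nodes, by Krull's intersection theorem. It is therefore zero. Hence
\[\dim H_\Gamma(\calF\otimes\omega^m\otimes L^{-i})\le\sum_{r\ge0}\dim H_\Gamma(\calF'\otimes\omega^m\otimes L^{-i-rn}).\]
The number of nonzero terms is at most a constant times $m+1$. There are none when $i$ exceeds such a bound.
\end{proof}

\subsection{Construction of the tower}
Let $E$ be a supersingular elliptic curve over $k$. Let $A_0=E\otimes_\bbZ\Lambda$, where $\Lambda$ is a lattice in the $\bbQ$-vector space $V^{\oplus J}$. Its isocrystal is $(N\otimes W,\Pi\sigma)$, and its rational prime-to-$p$ Tate module is $V^pA_0=V^{\oplus J}\otimes_\bbQ V^pE$.

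Since $G(\bbR)$ is compact, $V$ has an invariant positive definite form. This gives a polarization of $A_0$ and a $G$-invariant alternating form on $N$. After multiplying by a power of $p$, the latter defines a quasi-polarization of fixed degree on the universal $p$-divisible group over $\calD$.

For a neat compact open subgroup $K'\subset\on{Sp}(V^pA_0)$, let $\calS_{K'}$ be the Siegel moduli scheme over $k$ with level $K'$ and with this degree at $p$. Let $\calS=\varprojlim\calS_{K'}$, on which $\on{Sp}(V^pA_0)$ acts. The Hodge bundle $\omega$ is ample on $\calS_{K'}$ \cite[Ch.~IX]{MB}. The locus of $p$-rank zero is closed and proper \cite{Oo}.

On each chart, the quasi-isogeny $\rho$ defines a polarized abelian scheme with a full prime-to-$p$ level structure. By the Serre--Tate theorem and Grothendieck's existence theorem, we obtain morphisms
\[\psi_z:Z_z\to\calS\quad(z\in\calC),\qquad\psi_{g,j}:\Spec R_j\to\calS .\]
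The germ of $\psi_{g,j}$ at $z$ is $\psi_z\theta_z$. For $\gamma\in G(\bbQ)$ we have $\psi_{\gamma z}=\gamma\circ\psi_z$, where on the right $\gamma$ acts through $G(\bbA_f^p)$.

Let $Y_{K'}\subset\calS_{K'}$ be the closure of the image of $\psi_z$. It does not depend on $z$, because $R_j$ is a domain, $\theta_z$ is surjective, and the nodes are connected by lines. It is projective, since it lies in the locus of $p$-rank zero. Let $\widetilde Y_{K'}$ be its normalization. The maps $\psi_z$ and $\psi_{g,j}$ are dominant with normal source, so they lift uniquely to $\widetilde Y_{K'}$. Define
\[X=\varprojlim\widetilde Y_{K'} .\]

The stabilizer of $\varprojlim Y_{K'}$ in $\on{Sp}(V^pA_0)$ is a closed subgroup $\Delta$ which contains $G(\bbQ)$. By strong approximation it contains $G(\bbA_f^p)$, which therefore acts on $X$. If $K''\subset K'$ is open and normal, then $\widetilde Y_{K''}$ is a connected component of the pullback of $\calS_{K''}$ to $\widetilde Y_{K'}$. So $X\to\widetilde Y_{K'}$ is a pro-\'etale torsor under $\Delta\cap K'$.

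\begin{prop}\label{alg}
We have $\dim Y_{K'}=d$, and $G(\bbA_f^p)\cap K'$ has finite index in $\Delta\cap K'$.
\end{prop}
\begin{proof}
Let $z$ be a node. Let $R$ be an Artinian quotient of $\calO(Z_z)$ over which the $p$-divisible group is constant. By rigidity its endomorphism $\Pi$ is constant too, so $\Pi$ kills $P/Q$. Then $\Fil_y$ contains the image of $\Pi$, and equals it for reasons of rank. Hence $\Spec R\to\Fl_w$ is constant, and $R=k$. Thus $Z_z$ is a closed subscheme of the spectrum of a complete local ring of $\calS_{K'}$, and $\dim Y_{K'}\ge d$.

Put $\Gamma'=G(\bbQ)\cap K'$. Pulling back by the $\psi_z$ embeds $H^0(\widetilde Y_{K'},\omega^m)$ into $H_{\Gamma'}(\omega^m)$. So Proposition \ref{growth} gives $\dim Y_{K'}\le d$.

Now apply the same estimate to an open normal subgroup $K''\subset K'$, with $\Gamma''=G(\bbQ)\cap K''$. Comparing the coefficients of $m^d$, we find
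\[[\Delta\cap K':\Delta\cap K'']\cdot\frac{(\omega^d\cdot\widetilde Y_{K'})}{d!}\le C\nu(\Gamma'')\le C\nu(\Gamma')\,[\Gamma':\Gamma''].\]
Thus the index of the image of $\Gamma'$ in $(\Delta\cap K')/(\Delta\cap K'')$ is bounded independently of $K''$. So the closure of $\Gamma'$ has finite index in $\Delta\cap K'$.
\end{proof}

We call $K\subset G(\bbA_f^p)$ sufficiently small if it lies in a neat $K'$. Then $X_K=X/K$ is finite \'etale over $\widetilde Y_{K'}$. This proves parts (1) and (2) of Theorem \ref{MainI}.

\section{Proofs II: the crystalline tensors}\label{PfII}

\subsection{Extension of the tensor}
Fix $K$ and put $\Gamma=G(\bbQ)\cap K$. Let $P$ now be the module of the display of $A$ over $X_K$. Over $Z_z$ it carries the tensor $s$.

\begin{prop}\label{tensor}
There is a unique section $\tilde s$ of $\bbV(P)$ over $X_K$ whose pullback to $Z_z$ is $s$ for every node $z$.
\end{prop}
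\begin{proof}
Uniqueness holds because $Z_z\to X_K$ is dominant. Write $(-)^\otimes$ for a fixed tensor product of copies of a module and its dual. Let $\mathbb D$ be the $F$-isocrystal of $A$ on the smooth locus $X_K^{\rm sm}$; it is overconvergent \cite{Et}. Let $B$ be the space of horizontal sections of the overconvergent isocrystal $\mathbb D^\otimes$.

\emph{Step 1: the dimension of $B$.} Descend $X_K$ and $A$ to a finite field. Then $\mathbb D^\otimes$ and $(V_lA)^\otimes$ are pure, and up to a Tate twist they have the same Frobenius polynomials \cite{KM}. For a pure lisse sheaf or overconvergent $F$-isocrystal on a smooth variety, the dimension of the geometric $H^0$ is the number of poles of top weight of the $L$-function of the dual \cite[\S3.4]{DA}. So $\dim B$ is the dimension of the monodromy invariants in $(V_lA)^\otimes$. Since $X_K$ is normal, the monodromy group over $X_K^{\rm sm}$ is $K$. Therefore
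\begin{equation}\label{dimB}
\dim B=\dim(N^\otimes)^G .
\end{equation}
Each $\tau\in B$ gives a section of $P^\otimes[1/p]$ over $X_K^{\rm sm}$. Its coordinates are, up to a power of $p$, Witt vectors of regular functions. So it extends to $X_K$ by normality.

\emph{Step 2: near a node.} Let $z$ be a node and $R=k[[y_1,\dots,y_d]]$. Put $\gamma=u_{j_1}(y_1)\cdots u_{j_d}(y_d)$, form $\tilde\gamma$ with the Teichm\"uller lifts of the $y_i$, and let $b=\sigma(\tilde\gamma)^{-1}$. By \eqref{Qtilde} this is a deformation of $z$, so it gives a morphism $\Spec R\to Z_z$. The primes $(y_1,\dots,y_i)$, $0\le i\le d$, map to distinct strata. Their images form a chain of length $d$, so the morphism is dominant.

This display comes from a window over $\tilde R=W[[y_1,\dots,y_d]]$, with $\sigma(y_i)=y_i^p$. By \cite{Zi2}, the value of the Dieudonn\'e crystal on $\tilde R$ is $(M\otimes\tilde R,b\Pi\sigma)$. The matrix $\Omega$ of its connection satisfies
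\[\Omega=-db\cdot b^{-1}+\Ad(b\Pi)\,\sigma^*\Omega .\]
On one-forms $\sigma^*$ is divisible by $p$, so $\Ad(b\Pi)\sigma^*$ is contracting by (S). Solving by iteration, we see that $\Omega$ takes values in $\Lie G$. Hence the constant $G$-invariant tensors are horizontal.

Choose $0\ne r\in R$ such that $\Spec R[1/r]$ maps to $X_K^{\rm sm}$. Let $\tilde R'$ be the $p$-adically completed localization of $\tilde R$ which lifts $R[1/r]$. The pullback of $\tau\in B$ has coordinates both in $\tilde R'[1/p]$ and in $W(R)[1/p]$. We have $\tilde R'\cap W(R^{\rm perf})=\tilde R$: this follows modulo each power of $p$ from $R[1/r]\cap R^{\rm perf}=R$. So $\tau$ pulls back to a horizontal section of $N^\otimes\otimes\tilde R$. In particular, $\tau$ is determined by its value at $z$.

\emph{Step 3: along the lines.} The space $B$ is an isocrystal over $k$. So it is spanned by elements $\tau$ with $\Phi^n\tau=p^i\tau$, where $n>0$ is even. On a chart, $\rho$ turns such a $\tau$ into an element of $N^\otimes\otimes W(k[a])$ on which $\sigma^n$ acts by a power of $p$. Such an element is constant. Hence each $\tau\in B$ has the same value $\tau_0\in N^\otimes\otimes W$ at all the nodes.

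For $\gamma\in\Gamma$, the nodes $z$ and $\gamma z$ have the same image in $X_K$. The two identifications of the isocrystal at this point with $N\otimes W$ differ by $\gamma$. So $\tau_0$ is fixed by $\Gamma$, which is Zariski dense in $G$. By Step 2 and \eqref{dimB}, the map $\tau\mapsto\tau_0$ is an isomorphism from $B$ onto $(N^\otimes)^G\otimes W$.

\emph{Step 4.} The representation $\bbV[1/p]$ is a direct summand of a sum of tensor constructions. So $\bbV(\mathbb D)$ has a horizontal section $\tilde s$ with value $s$ at the nodes. By Step 2 it equals $s$ over $R$, and hence over $Z_z$. In particular it is integral at the generic point of $X_K$. It is then a section of the integral crystal over $X_K^{\rm sm}$. By normality it is a section of $\bbV(P)$ over $X_K$.
\end{proof}

\begin{prop}\label{toD}
The display of $A$, with the tensor $\tilde s$, defines a morphism $X_K\to\calD$.
\end{prop}
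\begin{proof}
We apply Lemma \ref{good} to $(P,\tilde s)$. The generic point is good by Proposition \ref{tensor}. Let $z$ be a closed point, and let $O_C$ be the valuation ring of the completed algebraic closure of $k(\!(t)\!)$. Choose a morphism $\Spec O_C\to X_K$ which sends the closed point to $z$ and the generic point to a good point.

In a basis of $P$, the tensor $\tilde s$ maps $\Spec W(O_C)$ to the closure of the orbit of $s$. It maps the prime $(p)$ to the orbit, by our choice. It also maps $\Spec W(O_C)[1/p]$ to the orbit, which is closed in the generic fiber. We thus get a $\calG$-torsor on the punctured spectrum of $W(O_C)$. By Ansch\"utz \cite{An}, every torsor under a parahoric group scheme on this scheme is trivial. A trivialization is an isomorphism $(P,\tilde s)\cong(M,s)$ there. It extends over the closed point, since the ring of functions on the punctured spectrum is $W(O_C)$. So $z$ is good.

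The trivializations of $(P,\tilde s)$ therefore form an $L^+\calG$-torsor over $X_K$. Its total space is integral and maps equivariantly to $\calQ_{\GL}$. Over $Z_z$, for a node $z$, this map factors through the closed subscheme $\calQ$. Hence it does so everywhere.
\end{proof}

By uniqueness, $\tilde s$ is compatible with change of $K$ and with the action of $G(\bbQ)$. So $X\to\calD$ is invariant under $G(\bbA_f^p)=G(\bbQ)K$. Its restriction to a chart is the morphism of \S\ref{ss}, because the two tensors agree on the germ of the domain $R_j$ at a node.

\subsection{Proof of Theorem \ref{MainI}(3)}
Let $z$ be any closed point of $X_K$. Let $R_{\rm def}$ be the deformation ring of $A_z[p^\infty]$ over $k$. Propositions \ref{deform} and \ref{toD} give homomorphisms
\[R_{\rm def}\to\calO(Z_z)\to\widehat\calO_{X_K,z} .\]
The variety $X_K$ is \'etale over the normalization of a subvariety of $\calS_{K'}$. By excellence and the Serre--Tate theorem, $\widehat\calO_{X_K,z}$ is the normalization of the image of $R_{\rm def}$. So the second arrow is finite. It is injective, since both rings are domains of dimension $d$, and it is then birational. As $\calO(Z_z)$ is normal, it is an isomorphism.

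Let $X_K^\sharp\to\Fl_w$ be given by the composition $X_K\to\calD\to[\Fl_w/\calG_k]$. By what we have just shown, on completions it is the action map $\calG_k\times\Fl_w\to\Fl_w$. So it is smooth of relative dimension $\dim\calG_k$. Its image is open, invariant, and contains the base point. Hence it is surjective.\qed

\subsection{Proof of Theorem \ref{MainI}(4)}
Write $X_{K,v}$ for the closed stratum attached to $\Fl_v$. It is normal of pure dimension $\ell(v)$. By Lemma \ref{torsion}, the ample bundle $\omega$ is torsion on each open stratum. So these strata contain no complete curves.

Let $Z\subset X_K$ be a closed subvariety of positive dimension whose generic point lies in the stratum of $v$. Then $\on{Ha}_v$ cuts out a nonzero effective divisor on $Z$. By induction $(L^{\dim Z}\cdot Z)>0$, and $L$ is ample by the Nakai--Moishezon criterion. The open strata are the nonvanishing loci of the sections $\on{Ha}_v$, so they are affine.

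If $\ell(v)\ge2$, the boundary of each component of $X_{K,v}$ supports an ample divisor, and is therefore nonempty and connected. Since $X_K$ is connected, descending induction on the dimension shows that $\bigcup_jX_{K,s_j}$ is connected.

Each $X_{K,s_j}$ is a smooth curve, and two of these curves meet only in $X_{K,1}$. A line of type $j$ maps onto a component of $X_{K,s_j}$, and exactly its nodes map to $X_{K,1}$. Every node lies on a line of each type. So the image of $\calC$ is open and closed in $\bigcup_jX_{K,s_j}$. Hence
\[\Gamma\backslash G(\bbQ_p)/\calG(\bbZ_p)\to X_{K,1}\]
is surjective.

Suppose that two nodes $g,g'$ have the same image. We obtain a self-quasi-isogeny $\gamma$ of $A_0$ with $\gamma gM=g'M$, which acts on $V^pA_0$ through $K$. Now
\[\End(A_0)_\bbQ=\End_\bbQ(V^{\oplus J})\otimes\End(E)_\bbQ ,\]
and $G$ is a closed $\bbQ$-subgroup of the unit group of this algebra. So $\gamma\in G(\bbQ)\cap K=\Gamma$. By Lemma \ref{closed}, $\gamma$ carries one node to the other. Thus the map is bijective. By strong approximation its source is $G(\bbQ)\backslash G(\bbA_f)/\calG(\bbZ_p)K$.\qed

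\section{Appendix: the conditions (S) and (P)}

\begin{lem}\label{P}
Condition {\rm(P)} holds if $q$ is large in terms of $w$. It holds for all $q$ if $w$ is a Coxeter element and $H$ is not of type $A$.
\end{lem}
\begin{proof}
Take any rational $\xi_0\in\mathbf a$. As $q\to\infty$, the point $\xi_v$ tends to $v^{-1}\xi_0$. There every $\beta>0$ with $vs_\beta<v$ is negative. This proves the first claim.

For the second, number the reflections so that $v=s_1\cdots s_r$; they are distinct. Put $\eta_0=v\xi_v$, $\eta_i=s_i\eta_{i-1}$ and $c_i=a_i(\eta_{i-1})$. Then $\eta_i=\eta_{i-1}-c_i\alpha_i^\vee$ and $\eta_r=\xi_v$. The roots in (P) are $\beta_i=s_r\cdots s_{i+1}(a_i)$, and $\beta_i(\xi_v)=-c_i$. Evaluating $a_j$ on the relation $q\eta_0-\eta_r=(q-1)\xi_0$ gives
\begin{equation}\label{matrix}
(q+1)c_j+q\sum_{i<j}\alpha_j(\alpha_i^\vee)c_i+\sum_{i>j}\alpha_j(\alpha_i^\vee)c_i=(q-1)a_j(\xi_0)>0 .
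\end{equation}

The affine Dynkin diagram is a tree. So there are integers $n_i$ with $n_j=n_i+1$ whenever $i<j$ are adjacent. Choose $m_i>0$ with $\sum_{i\in\mathbf S}m_i\alpha_i^\vee=0$, and put $z_i=m_iq^{n_i/2}$. With $z_i$ in place of $c_i$, the left side of \eqref{matrix} is at least $(\sqrt q-1)^2z_j>0$.

Choose $j$ with $c_j/z_j$ minimal. The off-diagonal coefficients in \eqref{matrix} are nonpositive. So $c_j\le0$ would make its left side nonpositive. Hence all $c_i$ are positive.
\end{proof}

\begin{proof}[Proof of Theorem \ref{MainII}]
For any $e$ and $f$, a field $F$ as in \S\ref{data} exists by weak approximation and Krasner's lemma. A form $H'$ exists by \cite{BH}. If the character of a representation of $H$ is invariant under the diagram automorphisms, then some multiple of it descends to $H'$. Taking multiples does not change the set of weights.

(1) Let $V$ be a multiple of the sum of the fundamental representations. Its weights do not depend on $F$. So (S) holds for large $e$, and (P) holds for large $f$ by Lemma \ref{P}. Any finite union of Schubert varieties lies in some $\Fl_w$ with $w$ as in \S\ref{data}.

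(2) Condition (P) holds by Lemma \ref{P}, and $\Fl_w$ is smooth. Choose a long simple root $\alpha_*$, with coefficient $m$ in the highest root, and take for $V$ a multiple of the representation shown below.
\[
\begin{array}{c|cccc}
H&F_4&E_6&E_7&E_8\\ \hline
V&26&27\oplus27^*&56&248\\
m&3&3&4&6\\
\max_\chi|\chi(\alpha_*^\vee)|/m&1/3&1/3&1/4&1/3
\end{array}
\]
Let $x_*$ be the vertex of $\mathbf a$ with $\alpha_*(x_*)=1/m$. It is fixed by all the simple reflections except $s_*$, and $s_*$ occurs at most once in any $v\le w$. So $vx_*-x_*$ is zero or a Weyl conjugate of $\alpha_*^\vee/m$. The last row of the table is less than $1/2$. Hence (S) holds for every $x\in\mathbf a$ close to $x_*$.
\end{proof}

\begin{rmk}
Let $W_*$ be the stabilizer of $x_*$. The verification of (S) applies to every $w\in W_*s_*W_*$ which involves all the simple reflections. So for large $p$, all these Schubert varieties are local models for the four exceptional groups over $\bbQ$ itself.
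\end{rmk}

\end{document}
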